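# Prime solutions of a form of degree $d$ in $12\cdot 2^d$ variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Hardy–Littlewood asymptotic formula for the prime zeros of an integral form of degree $d\ge 3$ whose singular locus has codimension at least $12\cdot2^d-21$. Earlier bounds had order $d^42^d$ for nonsingular forms and $d^24^d$ in general. For smooth complete intersections of $R$ forms of degree $d\ge2$, we show that $(d2^{d+2}+2)R+1$ variables suffice, in place of $4^{d+2}d^2R^5$.

## 1. Introduction

Let $F=(F_1,\dots,F_R)$ be integral forms of degree $d\ge2$ in $n$ variables, and put
$$\sigma=\max_{\beta\in\mathbb R^R\setminus\{0\}}\dim\{x\in\mathbb C^n:\nabla(\beta\cdot F)(x)=0\}.$$
Let $\lambda(x)=\log x$ if $x$ is prime, and $\lambda(x)=0$ otherwise. For a box $\mathcal B=\prod_j I_j\subset[0,1]^n$ with nonempty interior, set
$$N(P)=\sum_{x\in P\mathcal B\cap\mathbb Z^n,\ F(x)=0}\lambda(x_1)\cdots\lambda(x_n).$$
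Write $e(t)=e^{2\pi it}$ and
$$C(q,a)=\varphi(q)^{-n}\sum_{x\in((\mathbb Z/q)^\times)^n}e\Big(\frac{a\cdot F(x)}q\Big),\qquad I(\xi)=\int_{\mathcal B}e(\xi\cdot F(x))\,dx,$$
$$\mathfrak S=\sum_{q\ge1}\ \sum_{a\in(\mathbb Z/q)^R,\ (a,q)=1}C(q,a),\qquad \mathfrak J=\int_{\mathbb R^R}I(\xi)\,d\xi .$$
We say that *the Hardy–Littlewood formula holds* if, for every such box, $\mathfrak S$ and $\mathfrak J$ converge absolutely and
$$N(P)=\mathfrak S\mathfrak J\,P^{n-dR}+O_A\big(P^{n-dR}(\log P)^{-A}\big)\qquad\text{for all }A>0. \tag{1.1}$$
In that case $\mathfrak S\mathfrak J>0$ whenever $F$ has a nonsingular zero in the interior of $\mathcal B$ and in $(\mathbb Z_p^\times)^n$ for every $p$ (see §3.3). The Birch–Goldbach problem asks how many variables such a local-global principle needs.

### Previous results

For *integer* zeros of one form, Birch [B] needed $n-\sigma>(d-1)2^d$. Diao and Wurzinger [DW] recently reduced this to $n-\sigma\ge2^{d+1}-3$. For systems, Rydin Myerson [RM1, RM2, RM3] obtained the linear condition $n\ge d2^dR+R$, for smooth complete intersections when $d\le3$ and for generic ones when $d\ge4$.

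For *prime* zeros the known bounds are much larger. The first general theorem, by Cook and Magyar [CM], needed a tower-type number of variables. Yamagishi [Y] obtained an exponential bound for one form. The best bounds I know of are the following.

* For one form, Liu and Zhao [LZ] need
$$n-\sigma\ge12d(d-1)4^d+7(d-1)2^d+4d+8.$$
* For one nonsingular form of degree $d\ge4$, with a smooth weight, Diao and Yamagishi [DY] need
$$n\ge\big(24d^2(d-1)^2+7(d-1)\big)2^d+11.$$
* For nonsingular systems, Liu and Zhao [LZ] need $n\ge4^{d+2}d^2R^5$.

For one quadratic form, Zhao [Z] needs nine variables, and Green [G] needs eight in the generic case. We do not improve that case.

### New results

**Theorem 1.** *Let $R=1$ and $d\ge3$. The Hardy–Littlewood formula holds if*
$$n-\sigma\ge12\cdot2^d-21 .$$

This is less than six times the bound of [DW] for integer zeros. For $d\ge13$ it shows that Birch's theorem for one form holds in the primes throughout Birch's original range.

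| $d$ | 3 | 4 | 5 | 6 |
|---|---|---|---|---|
| Better of [LZ] and [DY] | 4740 | 37224 | 246684 | 1384651 |
| Theorem 1 | 75 | 171 | 363 | 747 |

(A separate treatment of cubic forms is announced in [DY]. I have not seen it.)

**Theorem 2.** *Let $R\ge1$ and $d\ge2$. The Hardy–Littlewood formula holds if*
$$n\ge d2^{d+2}R+2\sigma+3 .$$
*In particular, it holds for every smooth complete intersection with $n\ge(d2^{d+2}+2)R+1$.*

The last sentence uses the bound $\sigma\le R-1$ for smooth complete intersections [RM1, Lemma 1.1]. Linear growth in $R$ is the best possible order. Theorem 2 supplies the extension to prime variables asked about in [RM1, §1.2].

### Method and credits

The starting point is the method of Flores Galiote and Yeon [FY] for weighted forms, which builds on Schindler [Sc]. They difference in one block of variables at a time, so that the terms they cannot control disappear. They measure the gain by the *partial gradient variety*
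$$V_Y(G)=\{x:\partial_iG(x)=0\text{ for all }i\in Y\},$$
and they use subadditivity of codimension to return to the full singular locus.

We apply this idea to the phase $\beta\cdot F(y,v')-\alpha\cdot F(y,v)$. It shows that the operators with kernels $e(\alpha\cdot F)$ are almost orthogonal as $\alpha$ varies. The Cotlar–Stein argument [St, Ch. VII] then bounds the minor arcs, given only a logarithmic saving from one prime variable. Setting aside a few prime variables in this way follows [Z, LZ].

To prove almost orthogonality for one form, we adapt the dilated differencing of [DW] to pairs of frequencies. For systems we use the repulsion principle of [RM1], which has roots in work of Bentkus–Götze and Müller, together with a volume estimate for multilinear maps (Theorem 3).

### Notation

Put $L=\log P$, $[n]=\{1,\dots,n\}$ and $\mathbb T=\mathbb R/\mathbb Z$. We write $|\cdot|$ for the sup norm of a vector and $\|\cdot\|$ for its distance to the integer lattice. For operators, $\|\cdot\|$ is the operator norm. The derivative in direction $h$ is $\partial_h$. For $Y\subset[n]$ we regard $\mathbb Z^Y$ as a sublattice of $\mathbb Z^n$. Sums and counts run over integer points. The parameter $P$ is large, and implied constants may depend on $F$, $\mathcal B$ and any fixed exponents.

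## 2. Separating sets of variables

Fix a smooth $\omega:\mathbb R\to[0,1]$ supported in $(-1,2)$ and equal to $1$ on $[0,1]$. Write
$$\mathbb E_xf(x)=P^{-1}\sum_{x\in\mathbb Z}\omega(x/P)f(x),$$
and use the product measure for vectors. These measures have total mass $O(1)$.

For $Y\subset[n]$, write $x=(y,v)$ with $y\in\mathbb Z^Y$ and $v\in\mathbb Z^{Y^c}$. For $\alpha,\beta\in\mathbb T^R$ put
$$\Psi_Y(\alpha,\beta)=\mathbb E_{v,v'}\big|\mathbb E_y\,e\big(\beta\cdot F(y,v')-\alpha\cdot F(y,v)\big)\big|^2\ll1 .$$

**Definition.** The set $Y$ is *separating* if there are constants $0<\theta<1/4$ and $C$ with the following property. For all large $P$, the torus $\mathbb T^R$ can be partitioned into $O(L)$ measurable sets $\mathcal A$, each satisfying
$$\sup_{\alpha\in\mathcal A}\int_{\mathcal A}\Psi_Y(\alpha,\beta)^\theta\,d\beta\ll L^CP^{-dR}. \tag{2.1}$$

Put $c_Y(G)=\operatorname{codim}V_Y(G)$ and $c(Y)=\min_{\beta\in\mathbb R^R\setminus\{0\}}c_Y(\beta\cdot F)$. We shall prove three propositions.

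**Proposition A.** *Suppose that the $F_j$ are linearly independent and that, for every $i$, the set $[n]\setminus\{i\}$ is a disjoint union of two separating sets. Then the Hardy–Littlewood formula holds.*

**Proposition B.** *If $R=1$, $d\ge3$ and $c(Y)>6(2^d-2)$, then $Y$ is separating.*

**Proposition C.** *If $c(Y)>d2^{d+1}R$, then $Y$ is separating.*

*Proof of Theorems 1 and 2.* In both theorems $\sigma<n$, so the $F_j$ are linearly independent. Let $G=\beta\cdot F$ with $\beta\neq0$. Every component of $V_Y(G)$ is a cone, so the affine dimension theorem gives
$$c_{Y\cup Y'}(G)\le c_Y(G)+c_{Y'}(G),\qquad c_{\{i\}}(G)\le1 .$$
Also $c_{[n]}(G)\ge n-\sigma$.

For Theorem 1, put $t=6(2^d-2)+1$. The hypothesis reads $n-\sigma\ge2t+1$, so $c([n]\setminus\{i\})\ge2t$. Build $Y\subset[n]\setminus\{i\}$ by adding one index at a time. Each step increases $c(Y)$ by at most one, so we may stop when $c(Y)=t$. The remaining indices form a set $Y'$ with $c(Y')\ge t$. Now apply Propositions B and A.

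For Theorem 2, the same inequalities give $c(Y)\ge|Y|-\sigma$. Split $[n]\setminus\{i\}$ into two sets of size at least $d2^{d+1}R+\sigma+1$, and apply Propositions C and A. ∎

### Differencing in one block

Call a smooth function $W:\mathbb R^n\to\mathbb C$ *admissible* if its support and its derivatives of each order are bounded independently of $P$ and all other varying parameters. For a real phase $\phi$ put
$$\Sigma(W,\phi)=P^{-n}\sum_xW(x/P)e(\phi(x)),$$
$$D_Y(W,\phi)=P^{-|Y^c|}\sum_v\Big|P^{-|Y|}\sum_yW(x/P)e(\phi(x))\Big|^2 .$$
Thus $D_{[n]}=|\Sigma|^2$. Substituting $v'=v+u$ in the definition of $\Psi_Y$ gives, for a fixed admissible $W$,
$$\Psi_Y(\alpha,\beta)\ll\max_{u\in\mathbb Z^{Y^c},\ |u|\le3P}D_Y(W,\phi_u),\qquad \phi_u(x)=\beta\cdot F(x+u)-\alpha\cdot F(x). \tag{2.2}$$
For every $u$, the degree $d$ part of $\phi_u$ is $(\beta-\alpha)\cdot F$.

**Lemma 1.** *Let $W$ be admissible, $m\in\mathbb N$ and $1\le H\le P/m$. Then*
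$$D_Y(W,\phi)\ll H^{-|Y|}\sum_{h\in\mathbb Z^Y,\ |h|<H}\big|\Sigma\big(W_{mh},\,\phi(\cdot+mh)-\phi\big)\big|,$$
*where the weights $W_{mh}(t)=W(t+mh/P)\overline{W(t)}$ are admissible.*

*Proof.* Let $f(x)=W(x/P)e(\phi(x))$. For fixed $v$, replace $y$ by $y+ma$ and average over $a\in\mathbb Z^Y\cap[1,H]^Y$. Only $O(P^{|Y|})$ values of $y$ contribute, so Cauchy–Schwarz gives
$$\Big|\sum_yf(y,v)\Big|^2\ll P^{|Y|}H^{-2|Y|}\sum_{a,a'}\sum_yf\big(y+m(a-a'),v\big)\overline{f(y,v)} .$$
Sum over $v$ before taking absolute values. Each difference $h=a-a'$ occurs at most $H^{|Y|}$ times. ∎

## 3. Proof of Proposition A

Put $f_j=\lambda\cdot1_{PI_j}$ and
$$S(\alpha)=\mathbb E_x\,f_1(x_1)\cdots f_n(x_n)\,e(\alpha\cdot F(x)),$$
so that $N(P)=P^n\int_{\mathbb T^R}S(\alpha)\,d\alpha$. Let $\mathfrak M(Q)$ consist of the points $a/q+\xi P^{-d}$ with $q\le Q$, $(a,q)=1$ and $|\xi|\le Q$. Let $\mathfrak m(Q)$ be its complement.

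### 3.1. A logarithmic saving from one variable

We use Vinogradov's estimate for polynomial phases over primes, in the following form.

> **(V)** For every $K$ there is $K'$ such that the following holds for large $P$. Let $J\subset[0,P]$ be an interval and let $g(w)=\sum_{k\le d}g_kw^k$ be a real polynomial. If $|\sum_{w\in J}\lambda(w)e(g(w))|\ge PL^{-K}$, then some $1\le q\le L^{K'}$ satisfies $\|qg_k\|\le L^{K'}P^{-k}$ for all $1\le k\le d$.

This is the long-interval case of [MS, Theorem 1.3], applied to dyadic blocks. Proper prime powers contribute negligibly.

**Lemma 2.** *For every $K$ there is $B$ such that, for large $P$ and each $\alpha\in\mathfrak m(L^B)$, some $i\in[n]$ satisfies*
$$\mathbb E_{x'}\big|\mathbb E_{x_i}f_i(x_i)e(\alpha\cdot F(x))\big|^2\le L^{-2K}. \tag{3.1}$$
*Here $x'$ denotes the variables other than $x_i$.*

*Proof.* We first recall a standard fact.

$(*)$ *If $\|\xi h\|\le\eta$ for at least $tP\ge2$ integers $|h|\le4P$, and $\eta\le t/100$, then $\|q\xi\|\ll\eta/(t^2P)$ for some $1\le q\le16/t$.*

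Indeed, two of these integers differ by some $q\le16/t$, so $\rho=\|q\xi\|\le2\eta$. Suppose $\rho>0$. Along a residue class modulo $q$, the point $\xi h$ moves in steps of length $\rho$. The class therefore contains at most $(8P\rho/q+2)(4\eta/\rho)$ solutions. Summing over classes gives $tP\le32\eta P+8q\eta/\rho$, which proves $(*)$.

Now suppose (3.1) fails for a given $i$. Write $\alpha\cdot F=\sum_kg_k(x')x_i^k$, where $g_k$ is a form of degree $d-k$. By (V) and the pigeonhole principle, there is a single $q\le L^{O(1)}$ such that
$$\|qg_k(x')\|\le L^{O(1)}P^{-k}\qquad(1\le k\le d)$$
on a set $E$ of at least $L^{-O(1)}P^{n-1}$ points $|x'|\le2P$.

Let $\vartheta\,x_{j_1}\cdots x_{j_D}$ be a term of $g_k$, where $k\ge1$ and $D=d-k$. Apply Cauchy–Schwarz successively in the coordinate directions $\mathbf e_{j_1},\dots,\mathbf e_{j_D}$. We find at least $L^{-O(1)}P^D$ tuples $(h_1,\dots,h_D)$ with $|h_l|\le4P$ for which $E$ contains all vertices of some parallelepiped with edges $h_l\mathbf e_{j_l}$. Taking the alternating sum of $qg_k$ over these vertices gives
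$$\|bq\vartheta\,h_1\cdots h_D\|\le L^{O(1)}P^{-k},$$
where $b\le d!$ is a positive integer depending only on the monomial. Apply $(*)$ to each $h_l$ in turn, fixing the new denominator by the pigeonhole principle each time. This gives $\|q'\vartheta\|\le L^{O(1)}P^{-d}$ for some $q'\le L^{O(1)}$.

If (3.1) fails for every $i$, this conclusion holds for every coefficient $\vartheta$ of $\alpha\cdot F$. By linear independence, a fixed positive integer multiple of each $\alpha_j$ is a fixed integer combination of these coefficients. Hence $\alpha\in\mathfrak M(L^B)$ for some $B=B(K)$. ∎

### 3.2. The minor arcs

**Lemma 3.** *Under the hypotheses of Proposition A, for every $A$ there is $B$ such that*
$$\int_{\mathfrak m(L^B)}|S(\alpha)|\,d\alpha\ll P^{-dR}L^{-A}.$$

*Proof.* Let $K$ be large and take $B$ from Lemma 2. Partition $\mathfrak m(L^B)$ according to the least $i$ satisfying (3.1). Fix $i$ and write $[n]\setminus\{i\}=Y\sqcup Y'$ with both sets separating. Since $\Psi\ll1$, we may use the same $\theta$ for both. Refine by the two partitions in the definition. This leaves $O(L^2)$ sets $\mathcal A$, on each of which (3.1) holds and (2.1) holds for both $Y$ and $Y'$.

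Write $x=(y,z,w)$ with $y\in\mathbb Z^Y$, $z\in\mathbb Z^{Y'}$ and $w=x_i$. Consider the finite-dimensional $L^2$ spaces defined by $\mathbb E_z$ and $\mathbb E_y$. Let $U_\alpha$ be the operator from the first to the second with kernel
$$U_\alpha(y,z)=\mathbb E_w\,f_i(w)\,e(\alpha\cdot F(y,z,w)).$$
The operator norm is at most the Hilbert–Schmidt norm, so $\|U_\alpha\|\le L^{-K}$ on $\mathcal A$. The kernel of $U_\alpha^*U_\beta$ at $(z,z')$ is
$$\mathbb E_{w,w'}f_i(w)f_i(w')\,\mathbb E_y\,e\big(\beta\cdot F(y,z',w')-\alpha\cdot F(y,z,w)\big).$$
By Cauchy–Schwarz, its Hilbert–Schmidt norm is $O(L^2\Psi_Y(\alpha,\beta)^{1/2})$. For $\alpha,\beta\in\mathcal A$ we therefore have
$$\|U_\alpha^*U_\beta\|^{1/2}\ll\min\big(L^{-K},\,L\Psi_Y(\alpha,\beta)^{1/4}\big)\le L^{1-(1-4\theta)K}\,\Psi_Y(\alpha,\beta)^\theta .$$
The same bound holds for $\|U_\alpha U_\beta^*\|^{1/2}$, with $Y'$ in place of $Y$. By (2.1),
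$$\Delta:=\sup_{\alpha\in\mathcal A}\int_{\mathcal A}\Big(\|U_\alpha^*U_\beta\|^{1/2}+\|U_\alpha U_\beta^*\|^{1/2}\Big)d\beta\ll L^{C+1-(1-4\theta)K}P^{-dR}.$$

Choose a measurable $\chi$ with $|\chi|=1$ and $\chi S=|S|$, and put $U=\int_{\mathcal A}\chi(\alpha)U_\alpha\,d\alpha$. The Cotlar–Stein argument gives $\|U\|\le\Delta$, as follows. In the product
$$U_{\alpha_1}^*U_{\alpha_2}U_{\alpha_3}^*\cdots U_{\alpha_{2k}},$$
group adjacent factors in the two possible ways and take the geometric mean of the resulting bounds. Since $\|U_\alpha\|\le1$, the norm of the product is at most
$$\|U_{\alpha_1}^*U_{\alpha_2}\|^{1/2}\,\|U_{\alpha_2}U_{\alpha_3}^*\|^{1/2}\cdots\|U_{\alpha_{2k-1}}^*U_{\alpha_{2k}}\|^{1/2}.$$
Integrating over $\alpha_{2k},\dots,\alpha_1$ in turn gives $\|U\|^{2k}=\|(U^*U)^k\|\le\Delta^{2k-1}$. Now let $k\to\infty$.

Finally,
$$\int_{\mathcal A}|S(\alpha)|\,d\alpha=\Big\langle U\bigotimes_{j\in Y'}f_j,\ \bigotimes_{j\in Y}f_j\Big\rangle\ll L^n\Delta .$$
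Since $\theta<1/4$, the lemma follows on taking $K$ large and summing over $\mathcal A$ and $i$. ∎

### 3.3. The major arcs

For $q,|\xi|\le L^{O(1)}$, the Siegel–Walfisz theorem and partial summation give
$$S(a/q+\xi P^{-d})=C(q,a)I(\xi)+O\big(e^{-c_0\sqrt L}\big) \tag{3.2}$$
for some $c_0>0$. In this range the major arcs are disjoint.

As in [DW, Lemma 4.2], convergence follows from the minor arc bound. Put
$$\Theta(Q)=\sum_{q\le Q}\sum_{(a,q)=1}|C(q,a)|\int_{|\xi|\le Q}|I(\xi)|\,d\xi .$$
Let $B_1$ be the exponent in Lemma 3 for $A=1$. Given a large $Q$, choose $P$ with $L^{B_1}=Q$. Taking absolute values in (3.2) and integrating over $\mathfrak M(2Q)\setminus\mathfrak M(Q)$ gives
$$\Theta(2Q)-\Theta(Q)\ll Q^{-1/B_1}.$$
Hence $\Theta(\infty)-\Theta(Q)\ll Q^{-1/B_1}$. Both factors of $\Theta$ are positive, so $\mathfrak S$ and $\mathfrak J$ converge absolutely. Now take $Q=L^B$ with $B$ large in terms of $A$. Then (3.2) and Lemma 3 give (1.1). This proves Proposition A. ∎

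Positivity is standard. The series $\mathfrak S$ is the absolutely convergent product of the densities
$$\lim_{k\to\infty}p^{kR}\varphi(p^k)^{-n}\,\#\{x\in((\mathbb Z/p^k)^\times)^n:F(x)\equiv0\}.$$
By Hensel's lemma, a nonsingular zero in $(\mathbb Z_p^\times)^n$ makes this density positive. Since $I$ is integrable, the image under $F$ of Lebesgue measure on $\mathcal B$ has a continuous density, whose value at $0$ is $\mathfrak J$. By the implicit function theorem, a nonsingular zero in the interior of $\mathcal B$ makes this value positive.

## 4. One form: proof of Proposition B

Here $R=1$, $d\ge3$ and $c=c(Y)$. Let $p>d$ be prime. For an integral form $G$, let $c_{Y,p}(G)$ be the codimension of $V_Y(G)$ over $\overline{\mathbb F}_p$, and put $\rho_p(G)=c_{[n],p}(G)$. For all large $p$ we have $c_{Y,p}(F)=c$.

We use the following consequence of Deligne's bound and Poisson summation [DW, Lemma 2.3].

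> **(D)** Let $g\in\mathbb Z[x]$ have degree at most $j$, where $2\le j\le d$, and let $G$ be its degree $j$ part. If $W$ is admissible and $p\ge P$, then $\Sigma(W,g/p)\ll(\sqrt p/P)^{\rho_p(G)}$, uniformly in $g$.

When $G=0$ this is trivial.

The next lemma is where the partial gradient variety enters. The case $Y=[n]$ is [DW, Lemma 2.4], which rests on [BHB, Lemma 1].

**Lemma 4.** *Let $G$ be a form of degree $j$, possibly zero, with $3\le j\le d<p$. For $1\le H\le p/2$,*
$$H^{-|Y|}\sum_{h\in\mathbb Z^Y,\ |h|<H}H^{-\rho_p(\partial_hG)}\ll_{n,d}H^{-c_{Y,p}(G)}.$$

*Proof.* Work over $\overline{\mathbb F}_p$ and write $c'=c_{Y,p}(G)$. Let $A(x)=(\partial_i\partial_lG(x))_{i\in Y,\,l\in[n]}$, and put
$$\mathcal I=\{(x,h)\in\mathbb A^n\times\mathbb A^Y:A(x)^Th=0\},\qquad \mathcal I'=\{(x,w)\in\mathbb A^n\times\mathbb A^n:A(x)w=0\}.$$
Stratifying by rank shows that both varieties have codimension
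$$\min_t\big(t+\operatorname{codim}\{x:\operatorname{rank}A(x)=t\}\big).$$
By Euler's identity, $\mathcal I'$ meets the diagonal $w=x$ in a copy of $V_Y(G)$. Since $\mathcal I'$ is a cone, $\dim\mathcal I'-n\le n-c'$. Thus $\operatorname{codim}\mathcal I=\operatorname{codim}\mathcal I'\ge c'$.

The fibre of $\mathcal I$ over $h$ has codimension $\rho_p(\partial_hG)$. So the set $\{h:\rho_p(\partial_hG)=t\}$ has dimension at most $|Y|-c'+t$. This set is constructible uniformly in the coefficients of $G$, so its closure has degree $O_{n,d}(1)$. The vectors $|h|<H$ are distinct modulo $p$, and hence $O(H^{|Y|-c'+t})$ of them lie in the set. Summing over $0\le t\le n$ proves the lemma. ∎

### 4.1. Factorable denominators

We use the moduli of [DW]. Let $1\le T\le P^{1/4}$ and $H_i=T^{2^i}$. Let $k$ be the largest integer in $[1,d-2]$ with $H_k\le\sqrt P$, and put $X=(P/H_k)^2\ge P$. Let $\mathcal Q_T$ be the set of products of primes
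$$q=p\,m_1\cdots m_k,\qquad X<p\le2X,\qquad P/(2H_i)<m_i\le P/H_i .$$
Such a $q$ determines $p$, and determines the $m_i$ up to order. Define $\eta$ by
$$\eta P^d=X\prod_{i=1}^k\frac P{H_i}=P^{k+2}\,T^{-(2^{k+2}-2)}.$$
Changing the index from $j-1$ to $j$ in the last expression multiplies it by $P/H_j^2$. This factor is less than $1$ for $k<j\le d-2$. Together with the prime number theorem, this gives
$$T^{-(2^d-2)}\le\eta\le1,\qquad q\asymp\eta P^d\ \ (q\in\mathcal Q_T),\qquad|\mathcal Q_T|\gg\eta P^dL^{-d}. \tag{4.1}$$

Say that $q\in\mathcal Q_T$ *serves* $\gamma\in\mathbb T$ if $\|\gamma-a/q\|\le P^{-d}$ for some integer $a$ with $p\nmid a$.

**Lemma 5.** *If one modulus $q\in\mathcal Q_T$ serves both $\alpha$ and $\beta-\alpha$, then $\Psi_Y(\alpha,\beta)\ll T^{-2c}$.*

*Proof.* Let $a/q$ and $b/q$ be the approximations to $\alpha$ and $\beta-\alpha$. Fix $u$ in (2.2) and put
$$g_0(x)=(a+b)F(x+u)-aF(x).$$
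For suitable real representatives of $\alpha$ and $\beta$, the difference $\phi_u-g_0/q$ is a polynomial in $x/P$ with bounded coefficients. We absorb its exponential into the weight. It remains to bound $D_Y(W,g_0/q)$ for an admissible $W$.

For $h_1\in\mathbb Z^Y$ and $h_2,\dots,h_k\in\mathbb Z^n$, with $|h_i|<H_i$, define
$$g_i(x)=\frac{g_{i-1}(x+m_ih_i)-g_{i-1}(x)}{m_i}\in\mathbb Z[x].$$
This polynomial has degree at most $d-i$, and its degree $d-i$ part is $G_i=b\,\partial_{h_1}\cdots\partial_{h_i}F$. Put
$$\Sigma_i=\Sigma(W_i,\,m_1\cdots m_i\,g_i/q),$$
where $W_i$ is the weight obtained by differencing $i$ times as in Lemma 1. That lemma gives
$$D_Y(W,g_0/q)\ll H_1^{-|Y|}\sum_{h_1}|\Sigma_1|,\qquad|\Sigma_{i-1}|^2\ll H_i^{-n}\sum_{h_i}|\Sigma_i|\quad(2\le i\le k).$$

We claim that $\Sigma_i\ll H_i^{-\rho_p(G_i)}$ for $1\le i\le k$. For $i=k$ the phase is $g_k/p$, and the claim follows from (D) because $\sqrt p/P\ll H_k^{-1}$. If the claim holds for some $i\ge2$, then Lemma 4 with the full set of variables gives
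$$|\Sigma_{i-1}|^2\ll H_i^{-\rho_p(G_{i-1})}=H_{i-1}^{-2\rho_p(G_{i-1})}.$$
This proves the claim by downward induction.

Since $p\nmid b$, a final application of Lemma 4, now with the block $Y$, gives
$$D_Y(W,g_0/q)\ll H_1^{-c_{Y,p}(bF)}=T^{-2c}.\qquad∎$$

To find a common modulus, we need the second moment argument of [DW, §3] for arbitrary subsets of $\mathcal Q_T$.

**Lemma 6.** *Let $\mathcal Q\subset\mathcal Q_T$ be nonempty. Outside a set of measure $O(L/(\eta|\mathcal Q|))$, every $\gamma\in\mathbb T$ is served by $\gg\eta|\mathcal Q|$ moduli in $\mathcal Q$, and in particular by at least one.*

*Proof.* For $1\le m\le2P^d$ let
$$N_m(\gamma)=\#\{a\in\mathbb Z:|\gamma-a/m|\le P^{-d}\}\ll1.$$
This function has mean $2mP^{-d}$. Its Fourier coefficients vanish off the multiples of $m$, and $|\widehat N_m(m\ell)|\le\min(2mP^{-d},1/|\ell|)$.

Let $w_m$ be real weights supported on integers $m\le 2P^d$ with at most $d$ prime factors, counted with multiplicity. For such $m$, the divisor function satisfies $\tau(m\ell)\ll\tau(\ell)$. Parseval's identity and Cauchy–Schwarz over the divisors of each frequency give
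$$\operatorname{Var}\Big(\sum_mw_mN_m\Big)\ll\sum_mw_m^2\sum_{\ell\ge1}\tau(\ell)\min(mP^{-d},1/\ell)^2\ll LP^{-d}\sum_mw_m^2\,m. \tag{4.2}$$

Put $\mathcal N=\sum_{q\in\mathcal Q}(N_q-N_{q/p})$. Each summand is nonnegative and bounded, and it is nonzero only if $q$ serves $\gamma$. The mean of $\mathcal N$ is $\asymp\eta|\mathcal Q|$.

By (4.2), the sum $\sum_qN_q$ has variance $O(L\eta|\mathcal Q|)$. For the sum $\sum_qN_{q/p}=\sum_mw_mN_m$ we have
$$w_m\le2X,\qquad m\ll\eta P^d/X,\qquad\sum_mw_m=|\mathcal Q|.$$
So its variance is also $O(L\eta|\mathcal Q|)$. By Chebyshev's inequality, $\mathcal N$ is at least half its mean outside a set of the stated measure. ∎

### 4.2. The partition

Put $\kappa=3(2^d-2)$. Apply Lemma 6 to $\mathcal Q_T$ and call the exceptional set $E_T$. By (4.1),
$$\operatorname{meas}E_T\ll L^{d+1}P^{-d}\eta^{-2}\le L^{d+1}P^{-d}T^\kappa. \tag{4.3}$$
If $\alpha\notin E_T$, then $\gg\eta^2P^dL^{-d}$ moduli serve $\alpha$. Apply Lemma 6 again to this set of moduli, with $\gamma=\beta-\alpha$. By Lemma 5, for a suitable constant $C_1$,
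$$\operatorname{meas}\{\beta:\Psi_Y(\alpha,\beta)>C_1T^{-2c}\}\ll L^{d+1}P^{-d}\eta^{-3}\le L^{d+1}P^{-d}T^\kappa\qquad(\alpha\notin E_T). \tag{4.4}$$

Let $T$ run through $1,2,4,\dots,T_*$, where $T_*$ is the first power of $2$ exceeding $P^{1/4}$. Put $E_{T_*}=\mathbb T$. Since $\kappa\ge4d$, the final bound in (4.3) also holds for $T_*$. The $O(L)$ sets
$$\mathcal A_T=E_T\setminus\bigcup_{T'<T}E_{T'}$$
partition $\mathbb T$.

Fix $\alpha\in\mathcal A_T$. Then (4.4) is available at every level $T'<T$, and (4.3) bounds the measure of all of $\mathcal A_T$. Decomposing dyadically by the size of $\Psi_Y$, we obtain
$$\int_{\mathcal A_T}\Psi_Y(\alpha,\beta)^\theta\,d\beta\ll L^{d+1}P^{-d}\sum_{T'\le T}(T')^{\kappa-2c\theta},$$
where $T'$ runs through powers of $2$. Since $c>2\kappa$, we can choose $\theta<1/4$ with $2c\theta>\kappa$. The sum is then bounded, which proves Proposition B. ∎

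## 5. A volume estimate for symmetric multilinear maps

For systems we need a metric version of the codimension bound in Lemma 4.

**Theorem 3.** *Let $M_\beta:(\mathbb R^n)^r\to\mathbb R^m$ be a symmetric multilinear map depending linearly on $\beta\in\mathbb R^R$. Let $\mathcal K\subset\mathbb R^R$ be compact and let $c$ be a positive integer. Suppose that $\{x\in\mathbb C^n:M_\beta(x,\dots,x)=0\}$ has codimension at least $c$ for every $\beta\in\mathcal K$. Then for each $0<s<c$,*
$$v_\beta(\varepsilon):=\operatorname{vol}\{h\in[-2,2]^{nr}:|M_\beta(h)|\le\varepsilon\}\ll\varepsilon^s,$$
*uniformly in $\beta\in\mathcal K$ and $\varepsilon>0$.*

We use three standard facts about the multiplier ideal $\mathcal J(\mathfrak a^s)$ of a nonzero ideal sheaf $\mathfrak a$ on a smooth complex variety $\mathcal X$, for rational $s>0$.

1. **Integrability** [La, §9.3.D]. If $\mathfrak a$ is generated near $x$ by the components of $g$, then $\mathcal J(\mathfrak a^s)$ is trivial at $x$ exactly when $|g|^{-2s}$ is integrable near $x$.
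2. **Nadel vanishing** [La, §9.4]. Suppose $\mathcal X$ is projective, $\mathfrak a\otimes\mathcal O(A)$ is globally generated and $D-sA$ is ample, for integral divisors $A,D$. Then $H^i(\mathcal X,\mathcal O(K_{\mathcal X}+D)\otimes\mathcal J(\mathfrak a^s))=0$ for $i>0$.
3. **Restriction** [La, §9.5.A]. Let $\mathcal X'$ be a smooth subvariety not contained in the zero set of $\mathfrak a$. If $\mathcal J((\mathfrak a\mathcal O_{\mathcal X'})^s)$ is trivial at $x\in\mathcal X'$, then so is $\mathcal J(\mathfrak a^s)$.

The idea of combining vanishing with a finite group action goes back to Nadel [N].

**Lemma 7.** *Let $M:(\mathbb C^c)^r\to\mathbb C^m$ be symmetric and multilinear, with $M(x,\dots,x)\ne0$ for all $x\ne0$. Then $|M|^{-2s}$ is locally integrable for every rational $0<s<c$.*

*Proof.* Let $\mathcal X=(\mathbb P^{c-1})^r$ and write $\mathcal O(k)=\mathcal O(k,\dots,k)$. The components of $M$ are sections of $\mathcal O(1)$. Let $\mathfrak a$ be the ideal they define, and let $\mathcal Z$ be the subscheme defined by $\mathcal J=\mathcal J(\mathfrak a^s)$. We first show that $\mathcal Z$ is empty.

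Suppose not. Then $H^0(\mathcal X,\mathcal J)=0$. The anticanonical bundle is $\mathcal O(c)$ and $s<c$, so Nadel vanishing gives $H^i(\mathcal X,\mathcal J)=0$ for $i>0$. Thus $\mathcal O_{\mathcal Z}$ has the same cohomology as $\mathcal O_{\mathcal X}$, namely the constants in degree zero.

Let $\pi$ be the cyclic shift of the $r$ factors. It preserves $\mathfrak a$, and hence $\mathcal Z$. Its fixed points on $\mathcal X$ form the diagonal, which by hypothesis is disjoint from $\mathcal Z$. For $k\in\mathbb Z$ put
$$\ell(k)=\sum_i(-1)^i\operatorname{tr}\big(\pi\mid H^i(\mathcal Z,\mathcal O(k))\big).$$
We have just shown that $\ell(0)=1$.

Choose a basis $u_j$ of $H^0(\mathcal X,\mathcal O(1))$ consisting of eigenvectors of $\pi$, with eigenvalues $\zeta_j$. Fix an eigenvalue $\zeta$. By the Segre embedding, a common zero of the $u_j$ with $\zeta_j\ne\zeta$ is fixed by $\pi$. These sections therefore have no common zero on $\mathcal Z$, and their Koszul complex is exact there. Twisting by $\mathcal O(k)$ and taking alternating traces gives
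$$\prod_{j:\ \zeta_j\ne\zeta}(1-\zeta_jE)\,\ell=0,\qquad\text{where }(E\ell)(k)=\ell(k-1).$$
As $\zeta$ varies, these polynomials in $E$ have no common root, so they generate the unit ideal. Hence $\ell=0$, a contradiction.

So $\mathcal Z$ is empty, and $|M|^{-2s}$ is locally integrable in each affine chart of $\mathcal X$. Now divide $(\mathbb C^c)^r$ into regions according to the largest coordinate of each $h_j$. In each region write $h_j=t_jw_j$, with $w_j$ in the unit polydisc of a chart. The integrand, including the Jacobian, becomes
$$|M(w)|^{-2s}\prod_j|t_j|^{2(c-1-s)}.$$
This is locally integrable because $s<c$. ∎

*Proof of Theorem 3.* We may assume that $\varepsilon$ is small. Let $0<s<c$ be rational, let $\beta_0\in\mathcal K$, and put $g(\beta,h)=M_\beta(h)$.

*Complex integrability.* Choose a $c$-dimensional subspace $V\subset\mathbb C^n$ meeting the cone $\{M_{\beta_0}(x,\dots,x)=0\}$ only at $0$. Apply Lemma 7 on $\{\beta_0\}\times V^r$, and then the restriction theorem. This shows that $|g|^{-2s}$ is integrable on a complex neighbourhood of $(\beta_0,0)$.

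*Real integrability.* By Hironaka's theorem, the ideal generated by the components of $g$ has a log resolution defined over $\mathbb R$. Near each real point above $(\beta_0,0)$ there are real analytic coordinates $z_j$ in which $|g|\asymp\prod|z_j|^{a_j}$ and the Jacobian determinant has size $\asymp\prod|z_j|^{b_j}$. The same formulas hold for complex $z$. Complex integrability of $|g|^{-2s}$ forces $b_j-sa_j>-1$ for all $j$. This is also the condition for real integrability of $|g|^{-s}$. The resolution is proper, so $|g|^{-s}$ is integrable on a real neighbourhood of $(\beta_0,0)$.

*Uniformity.* By compactness and homogeneity in $h$, the function $|g|^{-s}$ is integrable on $\mathcal K'\times[-2,2]^{nr}$ for some neighbourhood $\mathcal K'$ of $\mathcal K$. If $|M_\beta(h)|\le\varepsilon$ and $|\beta'-\beta|\le\varepsilon$, then $|g(\beta',h)|\ll\varepsilon$. Therefore
$$v_\beta(\varepsilon)\ll\varepsilon^{s-R}\qquad(\beta\in\mathcal K). \tag{5.1}$$

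*Removing the loss.* Apply (5.1) to the direct sum of $k\ge2$ copies of $M_\beta$, acting on $(\mathbb R^{kn})^r$. This map satisfies the hypothesis with $kc$ in place of $c$, and it still has only $R$ parameters. Its sublevel set has volume $v_\beta(\varepsilon)^k$. Hence
$$v_\beta(\varepsilon)^k\ll_k\varepsilon^{kc-1-R}.$$
Taking $k$-th roots with $k$ large proves the theorem. ∎

## 6. Systems: proof of Proposition C

Put $r=d-1$ and $c=c(Y)$. For $\gamma\in\mathbb R^R$ define
$$M_\gamma(h_1,\dots,h_r)=\big(\partial_i\partial_{h_1}\cdots\partial_{h_r}(\gamma\cdot F)\big)_{i\in Y},$$
$$\delta(\gamma)=P^{-nr}\,\#\{h\in(\mathbb Z^n)^r:|h|\le P,\ \|M_\gamma(h)\|\le1/P\}.$$
The zero set of $M_\gamma(x,\dots,x)$ is $V_Y(\gamma\cdot F)$, so Theorem 3 applies on the sphere $|\beta|=1$. For $0<s<c$, $|\beta|=1$, $B\ge1$ and $\varepsilon\ge1/B$, it gives
$$\#\{|h|\le B:|M_\beta(h)|\le\varepsilon B^r\}\ll B^{nr}\varepsilon^s. \tag{6.1}$$
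Indeed, for the points counted, the cubes $h/B+[0,1/B)^{nr}$ are disjoint, and $|M_\beta|\ll\varepsilon$ on each of them.

**Lemma 8.** *Let $G$ be a vector-valued function of blocks $h_1,\dots,h_k$ with $N$ real coordinates in total. Suppose $G$ is affine in each block, and let $M$ be its part that is linear in every block. Fix $0<c_1\le1\le C_1$. For $1\le B\le P$, uniformly in $G$,*
$$\#\{|h|\le C_1P:\|G(h)\|\le C_1/P\}\ll(P/B)^N\,\#\{|h|\le c_1B:\|M(h)\|\le c_1/P\}.$$

*Proof.* Fix all blocks except $h_1$. Cut the range of $h_1$ into cubes of side $c_1B$. Cut the allowed range of $G(h)$ modulo $1$ into $O(1)$ cubes of side $c_1/P$. Choose the pair of cubes containing the most solutions, and subtract one of these solutions from all of them. The differences satisfy $|h_1|\le c_1B$ and $\|G_1(h)\|\le c_1/P$, where $G_1$ is the part of $G$ linear in $h_1$. Sum over the other blocks, and repeat with $h_2,\dots,h_k$. ∎

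**Lemma 9.** $\Psi_Y(\alpha,\beta)^{2^{d-2}}\ll\delta(\beta-\alpha)$.

*Proof.* For a real $a\times b$ matrix $A$ with $a,b\le n$, put
$$\nu(A)=P^{-b}\,\#\{|k|\le P:\|Ak\|\le1/P\},\qquad\nu^*(A)=P^{-b}\sum_{|k|\le P}(1+P\|Ak\|)^{-n-1}.$$
Cover $\mathbb T^a$ by a grid of cubes of side $1/P$, and apply Lemma 8 to $Ak-\xi$ for each centre $\xi$. This gives $\nu^*(A)\ll\nu(A)$.

We next show that $\nu(A)\ll\nu(A^T)$. Fix a smooth $w\ge0$ supported in $[-1,1]$, with $w(0)>0$ and $\widehat w\ge0$, and extend it to vectors as a product. Consider
$$P^{-a-b}\sum_{k,x}w(k/P)\,w(x/P)\,e(x\cdot Ak).$$
By Poisson summation, the normalised sum over $x$ is nonnegative. It is $\gg1$ when $\|Ak\|\le c_1/P$, for a small constant $c_1$. By Lemma 8 the whole expression is therefore $\gg\nu(A)$. Summing over $k$ first shows that it is $\ll\nu^*(A^T)$. Altogether,
$$\nu^*(A)\ll\nu(A)\ll\nu(A^T). \tag{6.2}$$

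Now put $\gamma=\beta-\alpha$ and start from (2.2). Apply Lemma 1 with $m=1$ and $H=P$, once in the block $Y$ and then $d-2$ times in all variables. Call the shifts $k\in\mathbb Z^Y$ and $h_1,\dots,h_{d-2}\in\mathbb Z^n$. The final phase is affine in $x$, with gradient
$$A_hk=\nabla\partial_k\partial_{h_1}\cdots\partial_{h_{d-2}}(\gamma\cdot F),$$
which does not depend on $u$. By Poisson summation, the final normalised sum is $O((1+P\|A_hk\|)^{-n-1})$. Hölder's inequality now gives
$$\Psi_Y(\alpha,\beta)^{2^{d-2}}\ll P^{-(d-2)n}\sum_{|h_1|,\dots,|h_{d-2}|\le P}\nu^*(A_h).$$
Since $A_h^Tx=M_\gamma(h_1,\dots,h_{d-2},x)$, the lemma follows from (6.2). ∎

**Lemma 10.** *Let $0<s<c$. For $\gamma\ne0$ put $Q(\gamma)=\min(|\gamma|P^d,\,|\gamma|^{-1/r})$. Then*
$$\delta(\gamma)\ll Q(\gamma)^{-s}\qquad\text{and}\qquad\delta(\gamma)\,\delta(\gamma')\ll\delta(\gamma-\gamma'),$$
*the second bound holding for all $\gamma,\gamma'$.*

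The second bound is an analogue of the subadditivity of analytic rank [Lo].

*Proof.* Write $Q=Q(\gamma)$, and note that $Q\le P$. Choose a small constant $c_2>0$ and put $B=\min(P,\,c_2|\gamma|^{-1/r})$, so that $|M_\gamma(h)|\le1/2$ whenever $|h|\le B$. Then $B\ge c_2Q$. We may assume $c_2Q\ge1$, since otherwise the first bound is trivial. Lemma 8 gives
$$\delta(\gamma)\ll B^{-nr}\,\#\{|h|\le B:|M_\gamma(h)|\le1/P\}.$$
For either value of $B$ we have $(P|\gamma|B^r)^{-1}\ll1/Q$. The first bound now follows from (6.1) with $\beta=\gamma/|\gamma|$ and $\varepsilon\asymp1/Q$.

For the second bound, consider pairs $(h,h')$ counted by $\delta(\gamma)$ and $\delta(\gamma')$ respectively. Some difference $t=h'-h$ occurs for $\gg P^{nr}\delta(\gamma)\delta(\gamma')$ pairs. For these pairs,
$$\|M_\gamma(h)-M_{\gamma'}(h+t)\|\le2/P.$$
The function of $h$ on the left is affine in each block, with multilinear part $M_{\gamma-\gamma'}$. Apply Lemma 8 with $B=P$. ∎

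*Proof of Proposition C.* Choose $s$ with $d2^{d+1}R<s<c$. For $0<t\ll1$ let
$$E(t)=\{\gamma\in[0,1]^R:\delta(\gamma)\ge t\}.$$
By Lemma 10, distinct $\gamma,\gamma'\in E(t)$ satisfy $Q(\gamma-\gamma')\le Q_0$, where $Q_0\asymp t^{-2/s}$ and $Q_0\ge1$. That is,
$$|\gamma-\gamma'|\le Q_0P^{-d}\qquad\text{or}\qquad|\gamma-\gamma'|\ge Q_0^{-r}.$$
Cover $[0,1]^R$ by $O(Q_0^{rR})$ cubes of side $\frac12Q_0^{-r}$. Each cube meets $E(t)$ in a set of diameter at most $Q_0P^{-d}$. Hence
$$\operatorname{meas}E(t)\ll Q_0^{dR}P^{-dR}\ll t^{-2dR/s}P^{-dR}.$$
Since $\delta\ll1$, integrating over $t$ gives
$$\int_{\mathbb T^R}\delta(\gamma)^\mu\,d\gamma\ll P^{-dR}\qquad\text{for every }\mu>2dR/s.$$
By the choice of $s$, we may take $\mu<2^{-d}$. Put $\theta=2^{d-2}\mu<1/4$. Lemma 9 then gives (2.1) with the single set $\mathcal A=\mathbb T^R$. ∎

This completes the proofs of Theorems 1 and 2.

**Remark.** Taking $Y=[n]$ and $\varepsilon\asymp1/B$ in (6.1) bounds the number of solutions of Rydin Myerson's auxiliary inequality by $B^{(d-2)n+\sigma+o(1)}$. By [RM1, Theorem 1.3], the asymptotic formula for *integer* zeros then holds whenever $n-\sigma>d2^dR$, with no genericity assumption. According to [DLS, §2.2], Rydin Myerson has removed the genericity assumption in lecture notes. I have not seen those notes and claim no priority for this consequence.

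## References

[B] B. J. Birch, *Forms in many variables*, Proc. Roy. Soc. Ser. A 265 (1962).

[BHB] T. D. Browning and D. R. Heath-Brown, *Rational points on quartic hypersurfaces*, J. reine angew. Math. 629 (2009).

[CM] B. Cook and Á. Magyar, *Diophantine equations in the primes*, Invent. Math. 198 (2014).

[DLS] K. Destagnol, J. Lyczak and E. Sofos, *Local solubility in generalised Châtelet varieties*, arXiv:2504.11388.

[DW] Y. Diao and L. Wurzinger, *Forms and polynomial covers in many variables*, arXiv:2611.33114.

[DY] Y. Diao and S. Yamagishi, *Prime points on smooth hypersurfaces*, arXiv:2610.09735.

[FY] D. Flores Galiote and K. Yeon, *On weighted forms in many variables*, arXiv:2608.28774.

[G] B. Green, *Quadratic forms in 8 prime variables*, arXiv:2108.10401.

[La] R. Lazarsfeld, *Positivity in Algebraic Geometry II*, Springer, 2004.

[Lo] S. Lovett, *The analytic rank of tensors and its applications*, Discrete Analysis (2019).

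[LZ] J. Liu and L. Zhao, *On forms in prime variables*, Trans. Amer. Math. Soc. 376 (2023); arXiv:2105.12956.

[MS] K. Matomäki and X. Shao, *Discorrelation between primes in short intervals and polynomial phases*, Int. Math. Res. Not. (2021); arXiv:1902.04708.

[N] A. M. Nadel, *Multiplier ideal sheaves and Kähler–Einstein metrics of positive scalar curvature*, Ann. of Math. 132 (1990).

[RM1] S. L. Rydin Myerson, *Quadratic forms and systems of forms in many variables*, Invent. Math. 213 (2018); arXiv:1512.06003.

[RM2] S. L. Rydin Myerson, *Systems of cubic forms in many variables*, J. reine angew. Math. 757 (2019); arXiv:1701.03901.

[RM3] S. L. Rydin Myerson, *Systems of forms in many variables*, arXiv:1709.08917.

[Sc] D. Schindler, *Bihomogeneous forms in many variables*, J. Théor. Nombres Bordeaux 26 (2014).

[St] E. M. Stein, *Harmonic Analysis*, Princeton University Press, 1993.

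[Y] S. Yamagishi, *Diophantine equations in primes: density of prime points on affine hypersurfaces*, Duke Math. J. 171 (2022).

[Z] L. Zhao, *The quadratic form in nine prime variables*, Nagoya Math. J. 223 (2016).
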